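# Network Diversion in quasi-polynomial time, and sharper bounds for Two-Sets Cut-Uncut

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic quasi-polynomial-time exact algorithm for undirected Network Diversion and for Two-Sets Cut-Uncut with three terminals. Hence neither problem is NP-hard unless all of NP can be solved in quasi-polynomial time. We also solve Two-Sets Cut-Uncut in time $2^{O(k)}n^2$ on graphs at distance $k$ from cographs, improving the $k^{O(k)}n^3$ theorem of Bentert, Fomin, Hauser and Saurabh. Finally, we prove their conjecture that the problem is W[1]-hard parameterized by clique-width.

## 1. Introduction

In **Two-Sets Cut-Uncut** we are given a connected graph and disjoint terminal sets $S,T$. We must colour the vertices red and blue so that $S$ lies in one red component and $T$ in one blue component, minimizing the number of bichromatic edges. We assume $S,T\neq\emptyset$. In an optimal colouring both colour classes are connected, since recolouring a terminal-free component lowers the cost. A cut with two connected sides is a *bond*.

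In **Network Diversion** we are given a connected undirected graph, vertices $s,t$ and an edge $f$. We seek a smallest inclusion-minimal $s$–$t$ cut containing $f$.

### Previous results

Bentert, Fomin, Hauser and Saurabh [1] classified Two-Sets Cut-Uncut for most standard graph parameters. Their main algorithmic theorem gives time $k^{O(k)}n^3$, where $k$ is the vertex-deletion distance to cographs. They left three parameters open:

- clique-width $w$, for which they gave an $f(w)n^{O(w)}$ algorithm and conjectured W[1]-hardness;
- the number of terminals, where they singled out the long-standing question of whether Network Diversion is polynomial or NP-hard (see also [3, 4]);
- distance to interval graphs.

Two-Sets Cut-Uncut is W[1]-hard in the number of terminals, but fixed-parameter tractable in it on planar graphs [2]. It is fixed-parameter tractable in the cut size [5] and has subexponential algorithms on intersection graphs of similarly sized fat objects [6]. Planar Network Diversion can be solved in time $O(n\log n)$ [3].

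The three-terminal case is the connectivity-preserving minimum edge cut problem of Duan and Xu [7]. On general graphs, the best result I know is Duan's recent $O(\log n)$-approximation [8]. I know of no earlier subexponential exact algorithm for this problem, or for Network Diversion, on general graphs.

### New results

**Theorem 1.** Given a connected multigraph with $m$ edges and two edges $e,f$, a smallest bond containing both, if one exists, can be found deterministically in time $m^{O(\log^{10}m)}$.

**Corollary 2.** Network Diversion and three-terminal Two-Sets Cut-Uncut can be solved exactly in time $2^{O(\log^{11}m)}$. With nonnegative rational edge weights, they can be $(1+\varepsilon)$-approximated in time $2^{O(\log^{11}(m/\varepsilon))}$.

In particular, NP-hardness of either unweighted problem would refute the Exponential Time Hypothesis (ETH).

**Theorem 3.** Two-Sets Cut-Uncut can be solved deterministically in time $2^{O(k)}n^2$, where $k$ is the distance to cographs.

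**Theorem 4.** Two-Sets Cut-Uncut is W[1]-hard parameterized by clique-width $w$, even if $|T|=1$ and a $w$-expression is given. Under ETH it has no $f(w)n^{o(w)}$ algorithm.

I do not obtain polynomial time in Theorem 1. The case $|S|=|T|=2$, larger fixed numbers of terminals, and interval graphs also remain open.

*Proof of Corollary 2.* For Network Diversion, add an edge $e=st$. For terminal sets $\{s\}$ and $\{t_1,t_2\}$, add edges $e=st_1$ and $f=st_2$. In the weighted case the added edges get weight zero.

For weights, guess the largest weight $\omega$ in an optimal bond. Replace each weight $w\le\omega$ by $1+\lfloor wm/(\varepsilon\omega)\rfloor$, or by $1$ if $\omega=0$. Give each heavier edge one more than the sum of these new weights. Represent the new weights by parallel edges and apply Theorem 1. The additive error is at most $\varepsilon\omega\le\varepsilon\,\mathrm{OPT}$. ∎

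### Idea of the proof of Theorem 1

As in Dijkstra's algorithm, we compute the optimum for $e$ and every other edge in increasing order. The values already known define a sequence of vertex separators, one for each *level*.

If an ordinary minimum cut is cheaper than the optimum by $\mu$, it leaves a *gap* of at least $\mu$ levels between its bond through $e$ and its bond through $f$. We show that, after polylogarithmically many guesses, some separator in a long gap can be contracted to polylogarithmically many vertices without losing the optimum. We split there and recurse. Each split halves the number of places where a long gap can lie.

## 2. Levels

Let $G=(V,E)$ be connected and loopless. Write $\delta(X)$ for the cut with sides $X$ and $V\setminus X$. A cut *splits* a vertex set if that set meets both sides. We use these standard facts [9]:

- Bonds are the minimal nonempty cuts, and every cut is a disjoint union of bonds.
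- A symmetric difference of cuts is a cut. It separates two vertices exactly when an odd number of those cuts do.
- Two edges lie in a common bond exactly when they lie in a common block.
- The cuts (bonds) of $G/C$ are the cuts (bonds) of $G$ disjoint from $C$.

Fix $e$. Let $d(z)$ be the smallest size of a bond containing $e$ and $z$, or $\infty$ if there is none. The value $d(e)$ is an ordinary minimum cut.

For $\ell=1,\dots,m$ in turn, and for each $f\ne e$ with $d(f)\ge\ell$, we test whether $d(f)=\ell$. The test outputs only verified bonds through $e$ and $f$, and its time bound holds unconditionally. It therefore suffices to find a bond of size $\ell$ under the following assumption, in force through Section 5:

> $d(f)=\ell$, and $\min\{d(z),\ell\}$ is known for every edge $z$.

A *level* is an integer $r\in[0,\ell)$. An *$r$-bond* is a bond of size at most $r$ containing $e$. Define:

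- $U_r$: the vertex set of the component containing $f$ in the graph formed by the edges with $d>r$;
- $\partial_r$: the vertices of $U_r$ having a neighbour outside $U_r$.

Both sets are computable, and $U_r$ shrinks as $r$ grows. No $r$-bond splits $U_r$. Hence every edge of $G[U_r]$ has $d>r$.

The *outer side* of an $r$-bond is the side not containing the ends of $f$. Let $P_r$ be the set of edges with an end in the outer side of some $r$-bond. This set is used only in the analysis, and it grows with $r$.

If nonempty, $P_r$ forms a connected subgraph, because every outer side is connected and contains an end of $e$. Every edge leaving $U_r$ lies in an $r$-bond, so $\partial_r\subseteq V(P_r)$.

**Lemma 5.** If a bond $K$ contains an edge of $P_r$ and an edge of $G[U_r]$, then $d(y)\le r+|K|$ for all $y\in K$.

*Proof.* Choose an $r$-bond $K_0$ whose outer side contains an end of an edge of $K$. Contract all edges outside $K_0\cup K$. Both sets remain bonds, so each lies in a block.

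If these blocks differed, the block containing $K$ would be a connected subgraph avoiding $K_0$, and would lie on one side of $K_0$. But $K$ touches both the outer side and $U_r$. So the blocks coincide, and $e$ and $y$ lie in a bond contained in $K_0\cup K$. ∎

**Lemma 6.**

(a) Any cut $K$ splits $\partial_r$ for at most $|K|$ levels $r$.

(b) If $K\ni f$ is a bond with $|K|<\ell-r$, then $K$ does not split $V(P_r)$, and $K\subseteq E(G[U_r])$.

*Proof.* (a) By decomposing $K$, we may assume it is a bond. If it splits $\partial_r$, it contains an edge of each of the connected graphs $P_r$ and $G[U_r]$. Lemma 5 gives
$$r<\max_{y\in K}d(y)\le r+|K|.$$
At most $|K|$ integers $r$ satisfy this.

(b) Lemma 5 with $y=f$ shows that $K\cap P_r=\emptyset$. So $K$ does not split $V(P_r)$, and some side $Y$ of $K$ avoids $\partial_r$. This side is connected and contains an end of $f$, so $Y\subseteq U_r\setminus\partial_r$. Every edge touching $Y$ therefore lies in $G[U_r]$. ∎

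## 3. Routing in Eulerian digraphs

The next lemma is a deterministic variant of the single-source oblivious routing of Ene, Miller, Pachocki and Sidford [10]. We prove the form we need, using the clustering of Călinescu, Karloff and Rabani [11] and Räcke's reweighting method [12].

In a digraph with root $o$, a *routing* $\pi$ assigns to each vertex $v$ a directed walk $\pi_v$ from $v$ to $o$, with $\pi_o$ trivial. For an arc $a$, let $\mathrm{load}_\pi(a)$ be the number of arcs $(x,y)$ such that $\pi_x$ and $\pi_y$ use $a$ a different number of times.

**Lemma 7.** There is an integer $\beta=O(\log^3m)$ with the following property. Given a connected Eulerian digraph with at most $2m$ arcs and a root, one can compute in polynomial time a list of routings such that, for every arc set $A$, some listed routing satisfies
$$\sum_{a\in A}\mathrm{load}_\pi(a)\le\beta|A|.$$

*Proof.* Discard loops, and assume there are at least two vertices. Let $p$ be the number of arcs. The digraph is strongly connected and has at most $p$ vertices.

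*Step 1: one routing for given lengths.* Let $\lambda_a\ge1$ be integer lengths with sum at most $2p$. We construct a routing with
$$\sum_a\lambda_a\,\mathrm{load}_\pi(a)\le\gamma p,\qquad\gamma=O(\log^3p).\tag{1}$$

Put $h=2+\lceil\ln p\rceil$ and $R_i=2p/(2h)^i$. We build successively finer vertex partitions $\mathcal Q_i$. Each part has a centre, not necessarily inside it. The centre $c_i(v)$ of the part containing $v$ satisfies $\mathrm{dist}(v,c_i(v))\le R_i$. The partition $\mathcal Q_0$ has one part, with centre $o$. Let $\nu_i$ count the arcs between different parts of $\mathcal Q_i$.

Given $\mathcal Q_i$, let $B_v(\sigma)$ be the set of vertices $u$ in the part of $v$ with $\mathrm{dist}(v,u)\le\sigma$. Distances are taken in the whole digraph.

Choose $\rho$ uniformly in $[R_{i+1}/2,R_{i+1}]$. Order the vertices with $o$ first and the rest uniformly at random. Let $c_{i+1}(v)$ be the first vertex of $B_v(\rho)$, and split each part according to $c_{i+1}$.

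Define
$$g_v(\sigma)=\begin{cases}-1&\text{if }\sigma<0,\\ h-1&\text{if }o\in B_v(\sigma),\\ \ln|B_v(\sigma)|&\text{otherwise.}\end{cases}$$
This function is nondecreasing, with total increase at most $h$.

Consider an arc $a=(x,y)$ inside a part. Given $\rho$, the probability that its ends get different centres is at most
$$[g_x(\rho)-g_y(\rho-\lambda_a)]+[g_y(\rho)-g_y(\rho-\lambda_a)].\tag{2}$$
Indeed, $I=B_x(\rho)\cap B_y(\rho)$ contains $B_y(\rho-\lambda_a)$, so both brackets are nonnegative. There are three cases.

- If $\lambda_a>\rho$, or $o$ lies in exactly one of the two balls, some bracket is at least $1$.
- If $o$ lies in both balls, the probability is $0$.
- Otherwise the probability is at most $(1-|I|/|B_x(\rho)|)+(1-|I|/|B_y(\rho)|)$. Now use $1-u\le\ln(1/u)$.

Rewrite (2) as
$$[g_x(\rho)-g_y(\rho)]+2[g_y(\rho)-g_y(\rho-\lambda_a)].$$
The first term sums to zero over all arcs, because the digraph is Eulerian. Its sum over the arcs inside parts is therefore at most $(h-1)\nu_i$. The second term has expectation at most $4h\lambda_a/R_{i+1}$, since $\int_{\mathbb R}(g_y(\sigma)-g_y(\sigma-\lambda_a))\,d\sigma\le h\lambda_a$. Thus some outcome satisfies
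$$\nu_{i+1}\le h\nu_i+8hp/R_{i+1}.$$

To find one, try every value of $\lfloor\rho\rfloor$ and fix the order one vertex at a time by conditional expectations. Each conditional separation probability is $0$, $1$, or $1-|I|/|B_x(\rho)\cup B_y(\rho)|$. By induction, $R_i\nu_i\le16hp$.

Stop at the first $i^*$ with $R_{i^*}<1$. Then $i^*=O(\log p)$ and $c_{i^*}(v)=v$. Let $\pi_v$ visit $c_{i^*}(v),\dots,c_0(v)=o$ along fixed shortest paths. The walk $\pi_o$ is trivial.

The step from $c_{i+1}(v)$ to $c_i(v)$ has length at most $R_i$, since $c_{i+1}(v)$ lies in the $\mathcal Q_i$-part of $v$. If $x,y$ are first separated in $\mathcal Q_{i+1}$, their walks agree except for prefixes of total length at most $4R_i$. So the left side of (1) is at most
$$\sum_i4R_i\nu_{i+1}\le128\,i^*h^2p.$$

*Step 2: reweighting.* Start with $y_a=1$ for every arc, and write $Y=\sum_ay_a$. Repeat the following $p$ times: apply Step 1 with $\lambda_a=\lceil py_a/Y\rceil$, list the resulting routing, and multiply each $y_a$ by $1+\mathrm{load}_\pi(a)/p$.

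By (1), each round multiplies $Y$ by at most $1+\gamma/p$. So finally $Y\le p\exp(\gamma)$. Loads are at most $p$, and $1+u\ge2^u$ on $[0,1]$. Hence the average load of any arc over the list is at most $\log_2Y=O(\log^3p)$. Averaging over the list proves the lemma. ∎

**Lemma 8.** One can compute in polynomial time a list of families $(\Sigma_r)_{0\le r<\ell}$ of edge sets such that:

- in every family, each $\partial_r$ lies in one component of $(V,\Sigma_r)$;
- for every $J\subseteq E$, some family satisfies $\sum_r|J\cap\Sigma_r|\le2\beta|J|$.

*Proof.* Replace each edge of $G$ by two opposite arcs and apply Lemma 7 with any root. For a listed routing and an edge $z$, let $X_z$ be the set of vertices whose walk traverses $z$ an odd number of times. Then $|\delta(X_z)|$ is at most the total load of the two arcs of $z$. Put
$$\Sigma_r=\{z:\delta(X_z)\text{ splits }\partial_r\}.$$

For distinct $x,y\in\partial_r$, the edges traversed an odd number of times in total by $\pi_x$ and $\pi_y$ contain an $x$–$y$ path. All these edges belong to $\Sigma_r$.

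By Lemma 6(a), an edge $z$ belongs to at most $|\delta(X_z)|$ of the sets $\Sigma_r$. Now apply Lemma 7 to the $2|J|$ arcs of $J$. ∎

## 4. States, gaps and separators

### 4.1 The potential

A *state* is a triple $(\hat G,S,T)$ where:

- $\hat G$ is a contraction of $G$, with loops discarded;
- $S,T$ are disjoint sets of vertices of $\hat G$, called the red and blue *terminals*;
- every vertex formed by merging is a terminal;
- $e$ and $f$ are both $S$–$T$ edges.

We regard vertex sets and cuts of $\hat G$ as vertex sets and cuts of $G$.

A cut of $\hat G$ is *consistent* if it comes from a colouring with $S$ red and $T$ blue. A *solution* is such a colouring in which both colour classes are connected. Its cut is a bond through $e$ and $f$, so it has at least $\ell$ edges. Call the solution *optimal* if it has exactly $\ell$. A state is *valid* if it has an optimal solution.

A *refinement* of a state contracts edges and adds terminals, without merging terminals of opposite colours. Every consistent cut of a refinement is consistent for the original state.

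Suppose a consistent cut $K$ with $|K|\le\ell$ contains disjoint bonds $K_e\ni e$ and $K_f\ni f$. Then the set of levels
$$\{r:\ |K_e|\le r<\ell-|K_f|\}$$
is a *gap* of the state.

A *$j$-cell* is an integer interval $[a2^j,(a+1)2^j)$, for integers $a,j\ge0$. It is *live* if it is contained in some gap. Let $L=1+\lfloor\log_2m\rfloor$. If no cell is live, put $\Phi=\Delta=0$. Otherwise let $j$ be largest such that some $j$-cell is live, let $q$ be the number of live $j$-cells, and put
$$\Phi=jL+1+\lfloor\log_2q\rfloor,\qquad\Delta=2^{j+2}.$$

The *potential* $\Phi$ is at most $L^2$ and never increases under refinement. It decreases if at most $q/2$ of the $j$-cells remain live. Every gap has at most $\Delta$ elements, since a longer one would contain a larger cell. The algorithm never computes gaps or $\Phi$.

Fix a maximum family of edge-disjoint $S$–$T$ paths with no internal terminals. Call them the *flow paths*, and let $F$ be their number.

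**Lemma 9.** In a valid state, $0\le\ell-F\le\Delta$.

*Proof.* A minimum consistent cut has $F\le\ell$ edges. Decompose it into bonds. If $F<\ell$, then $e$ and $f$ lie in different bonds, and these give a gap with at least $\ell-F$ elements. ∎

### 4.2 Attaching vertices to terminals

Construct a digraph $D_{\rm red}$ from $\hat G$ as follows. Orient each flow path towards its end in $S$. Replace every other edge by two opposite arcs. Identify all terminals into a root $o$ and discard loops. Let $D_{\rm blue}$ be the reverse digraph. Both are connected and Eulerian, so Lemma 7 gives a list of routings for each.

A *route* is a walk from one of these routings, read in $\hat G$ and stopped at the first terminal. A *basic walk* is a route, a subpath of a flow path, or a single edge, traversed in either direction. There are polynomially many basic walks.

Fix an optimal solution with cut $K^*$. Colours now refer to this solution. A *shortcut* is a walk between two distinct terminals that avoids $K^*$ and is a concatenation of at most three basic walks. Contracting a shortcut preserves the solution and reduces the number of terminals. Call the state *reduced* if it has no shortcut.

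**Lemma 10.** In a reduced valid state, there are a routing from each of the two lists and a partition $V(\hat G)=M_{\rm red}\cup M_{\rm blue}\cup N$, with all terminals in $N$, such that:

1. For each colour $c$, all vertices of $M_c$ have colour $c$, and $|\delta(M_c)|\le2(\beta+1)\Delta$.
2. For $v\in N$, the route of $v$ in the routing of its own colour avoids $K^*$. Denote its terminal by $\tau(v)$.
3. Every edge $xy\notin K^*$ inside $N$ has $\tau(x)=\tau(y)$.
4. With at most $2\Delta$ exceptions, every edge $xy\in K^*$ inside $N$ is the only $K^*$-edge of a flow path with ends $\tau(x)$ and $\tau(y)$.

*Proof.* Call an arc of $D_{\rm red}$ *bad* if, read in $\hat G$, it goes from red to blue. Each edge of $K^*$ gives at most one bad arc. The first $K^*$-edge of each flow path, counted from $S$, gives none. So there are at most $\ell-F\le\Delta$ bad arcs.

Choose a routing in which the bad arcs have total load at most $\beta\Delta$. Let $X$ be the set of vertices whose full walk contains a bad arc. Then $o\notin X$, and at most $\beta\Delta$ arcs leave $X$.

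Let $M_{\rm red}$ be the set of red vertices in $X$. An arc leaving $M_{\rm red}$ either leaves $X$ or is bad. Equally many arcs enter and leave $M_{\rm red}$, and every edge of $\delta(M_{\rm red})$ gives at least one such arc. Define $M_{\rm blue}$ symmetrically, and let $N$ be the remaining vertices. This proves 1 and 2.

If 3 failed, the edge and the routes of its ends would form a shortcut.

For 4, let $c_P\ge1$ count the $K^*$-edges on a flow path $P$, and let $c_0$ count those on no flow path. Then
$$c_0+\sum_P(c_P-1)=\ell-F\le\Delta.$$
Since $c_P\le2(c_P-1)$ when $c_P>1$, all but $2\Delta$ edges of $K^*$ are the only $K^*$-edge on a flow path.

Let $xy$ be such an edge inside $N$, with $x$ red. The prefix of the path ending at $x$, followed by the route of $x$, avoids $K^*$. It is not a shortcut, so the path starts at $\tau(x)$. Likewise it ends at $\tau(y)$. ∎

**Lemma 11.** In a reduced valid state with $\Phi=0$, every minimum $S$–$T$ cut gives an optimal solution.

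*Proof.* Here $\Delta=0$. Since $\hat G$ is connected, both sets $M_c$ are empty. By Lemma 10(3), $\tau$ is constant on each colour class, so $|S|=|T|=1$. A minimum cut between two vertices of a connected graph is a bond. ∎

### 4.3 Contracting a separator

Put $b=8\beta(4\beta+7)=O(\log^6m)$.

**Lemma 12.** Given a reduced valid state with $k$ terminals and $\Phi>0$, one can list $m^{O(k+b)}$ *candidates* in time $m^{O(k+b)}$, without knowing $K^*$. Each candidate is a refinement with at most $k+b+1$ terminals, possibly with a distinguished level $r$. In some candidate, $K^*$ is consistent and one of the following holds, where $j,q$ refer to the given state:

- **(A)** No $j$-cell is live.
- **(B)** Every vertex of $\partial_r$ lies in a terminal. At most $q/2$ live $j$-cells lie entirely below $r$, and at most $q/2$ lie entirely above $r$.

*Proof.* Take $M_{\rm red},M_{\rm blue},N,\tau$ and the routes from Lemma 10. These objects stay fixed throughout the proof. We regard the three sets as subsets of $V$.

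*Step 1: contract two routes per terminal.* For each terminal $i$, consider the levels $r$ at which $\tau^{-1}(i)$ meets $\partial_r$. If there are any, choose a vertex $v_i^-$ in this intersection at the smallest such level, and a vertex $v_i^+$ at the largest. Contract the routes of all the chosen vertices. They avoid $K^*$.

If the resulting state has no live $j$-cell, we have (A). Otherwise let $I$ be a median live $j$-cell of this state. Take a consistent cut $K$ of this state, with bonds $K_e,K_f$, whose gap contains $I$. Then
$$K^\circ=K\setminus(K_e\cup K_f)$$
is a cut, and $|K^\circ|\le\ell-|K_e|-|K_f|\le\Delta$.

**Claim.** If $r\in I$ and $x,y\in N\cap\partial_r$ have different colours, then $K^\circ$ separates $\tau(x)$ from $\tau(y)$.

To prove this, let $i\in\{\tau(x),\tau(y)\}$. By the choice of $v_i^\pm$ and the monotonicity of $U_r$ and $P_r$,
$$v_i^+\in U_r,\qquad v_i^-\in V(P_r).$$
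Both vertices have been merged with $i$, so neither $K_e$ nor $K_f$ separates them from $i$.

The bond $K_e$ is an $r$-bond, so it does not split $U_r$. By Lemma 6(b), $K_f$ does not split $V(P_r)$. Hence neither bond separates $\tau(x)$ from $\tau(y)$. But $K$ does, because these terminals have different colours. The claim follows.

*Step 2: a small exceptional edge set.* Let $J$ consist of $\delta(M_{\rm red})$, $\delta(M_{\rm blue})$, and all edges $xy$ inside $N$ for which $K^\circ$ separates $\tau(x)$ from $\tau(y)$.

By Lemma 10(3) and (4), all but $2\Delta$ edges of the last kind lie on distinct flow paths whose ends are separated by $K^\circ$. There are at most $|K^\circ|$ such paths. Therefore
$$|J|\le4(\beta+1)\Delta+2\Delta+\Delta=(4\beta+7)\Delta.$$
Since $|I|=\Delta/4$, Lemma 8 gives a listed family and a level $r\in I$ with $|J\cap\Sigma_r|\le b$.

*Step 3: contract the separator.* At most $b+1$ components of $(V,\Sigma_r\setminus J)$ meet $\partial_r$. Each such component $Z$ lies within one of $M_{\rm red}$, $M_{\rm blue}$ and $N$.

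- If $Z\subseteq M_c$, contract $Z$ and make it a terminal of colour $c$.
- If $Z\subseteq N$, then $\tau(Z)$ lies on one side of $K^\circ$, by the definition of $J$. By the claim, all vertices of $Z\cap\partial_r$ have one colour. Contract their routes in the routing of that colour.

All contracted edges avoid $K^*$. At most $b+1$ terminals are added, and every vertex of $\partial_r$ now lies in a terminal. Since $r\in I$ and refinement creates no live cells, (B) holds.

*Enumeration.* The construction is determined by:

- the two routings;
- at most $2k$ routes from Step 1;
- the family $(\Sigma_r)$ and the level $r$;
- the set $J\cap\Sigma_r$, of size at most $b$;
- one of four labels (case and colour) for each of at most $b+1$ components.

List all possibilities, discarding those that do not define a refinement. ∎

Consider a candidate satisfying (B). Put $E_{\rm in}=E(G[U_r])$ and $E_{\rm out}=E\setminus E_{\rm in}$. Only vertices of $\partial_r$ touch both edge sets. Thus every nonterminal has all its edges in one of them.

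**Lemma 13.** Let $K$ be the cut of any optimal solution of this candidate. Contracting $E_{\rm in}\setminus K$ gives a valid state of potential less than $\Phi$, in which every surviving edge of $E_{\rm in}$ is an $S$–$T$ edge. The same holds with $E_{\rm out}$ in place of $E_{\rm in}$.

*Proof.* A nonterminal on the chosen side has a monochromatic path to a terminal. Up to its first terminal, this path stays on that side. So the contraction merges every such nonterminal into a terminal.

We therefore obtain a valid state in which all surviving edges of the chosen side are $S$–$T$ edges. Every consistent cut of this state agrees with $K$ on that side.

Consider a gap of the new state, given by bonds $K_e,K_f$. Neither is contained in $K$, since it would be a proper subset of the bond $K$. Hence neither lies entirely in the chosen side.

- If that side is $E_{\rm in}$, Lemma 6(b) gives $|K_f|\ge\ell-r$. The gap lies entirely below $r$.
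- If that side is $E_{\rm out}$, then $K_e$ contains an edge with $d>r$, so $|K_e|>r$. The gap lies entirely above $r$.

In either case at most $q/2$ of the $j$-cells remain live. ∎

## 5. Proof of Theorem 1

When we solve one side of a separator, we do not yet know which edges are cut on the other side. We therefore work with *views*. A view of a state is obtained by deleting some $S$–$T$ edges and forgetting which vertices of $G$ form each terminal. Edges and nonterminals keep their names from $G$.

A view has the same solutions as the state, with costs shifted by a constant. Every $S$–$T$ edge is a one-edge flow path, gives no arc, and is never contracted. Vertices already inside terminals need no action in Lemma 12. Hence the routes, the possible shortcuts and views of the candidates can all be computed from a view.

**Procedure $\mathrm{Solve}(H,B)$.** The input is a view $H$ with $k$ terminals and an integer $B\ge0$.

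Try every sequence of at most $k$ contractions of possible shortcuts. These are walks between distinct terminals made of at most three basic walks, with the basic walks recomputed after each contraction. For each resulting view, do the following.

1. Compute a minimum $S$–$T$ cut.
2. If $B>0$, call $\mathrm{Solve}(H',B-1)$ for every candidate $H'$.
3. If $B>0$, consider every candidate $H'$ with a level $r$. Split its edges into graphs $H_{\rm out}$ and $H_{\rm in}$, each containing all terminals. For every partition $\Pi$ of the terminals into monochromatic classes:
   - Call $\mathrm{Solve}(H_{\rm out}/\Pi,B-1)$, where each class is identified to one terminal.
   - Let $\Pi'$ be the partition of the terminals into monochromatic components of $H_{\rm out}$ under the returned colouring.
   - Call $\mathrm{Solve}(H_{\rm in}/\Pi',B-1)$ and combine the two colourings.

Discard attempts that are ill-formed or in which a call fails. Lift all remaining colourings to $H$. Return the cheapest one that is a solution, or fail if there is none.

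**Correctness.** We show by induction on $B$ that if $H$ is a view of a valid state with potential at most $B$, the procedure returns an optimal solution.

Fix an optimal cut $K^*$. Some sequence of shortcut contractions reaches a reduced state without increasing the potential. If its potential is zero, step 1 succeeds by Lemma 11. Otherwise take the candidate promised by Lemma 12. In case (A), step 2 succeeds by induction.

In case (B), let $\Pi$ be the partition of the terminals by the components of $H_{\rm in}-K^*$. By Lemma 13, $H_{\rm out}/\Pi$ is a view of the valid state obtained by contracting $E_{\rm in}\setminus K^*$. This state has potential at most $B-1$. So the first call returns an optimal solution, which lifts to an optimal solution of the candidate. Call its cut $K^{**}$.

Now apply Lemma 13 to $K^{**}$. The graph $H_{\rm in}/\Pi'$ is a view of the valid state obtained by contracting $E_{\rm out}\setminus K^{**}$, again of potential at most $B-1$. The second call returns an optimal solution of that state. Its lift is exactly the combined colouring. This completes the induction.

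Initially, take the ends of $e$ and $f$ as terminals. Try each colouring of them that makes both edges bichromatic, and set $B=L^2$. One of these states is valid.

**Running time.** The recursion depth is $L^2=O(\log^2m)$. Every call has at most
$$4+(b+1)L^2=O(\log^8m)$$
terminals. So each call considers $m^{O(\log^8m)}$ combinations of shortcut sequences, candidates and partitions. The total time is $m^{O(\log^{10}m)}$. The outer loops over $\ell$ and $f$ add a polynomial factor. ∎

## 6. Proof of Theorem 3

We combine the cotree recursion of [1] with the parity idea of Cut&Count [13] and the rank-based method [14].

Find a set $X$ of at most $k$ vertices such that $G-X$ is a cograph, together with a binary cotree. As in [1], this takes time $2^{O(k)}n^2$. Move one $s\in S$ and one $t\in T$ into $X$. If $X=V$, use brute force. Otherwise try every colouring of $X$. All colourings below respect the terminals.

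A *signing* of a coloured graph assigns $+$ or $-$ to each vertex so that adjacent vertices of the same colour have the same sign, and $s,t$ have sign $+$. A colouring of $G$ with $a$ monochromatic components has $2^{a-2}$ signings. This number is odd exactly when both colour classes are connected.

Let $x$ be a cotree node with vertex set $V_x$, and let $c$ be a colouring of $V_x$. Its *cost* is the number of bichromatic edges of $G[X\cup V_x]$ with an end in $V_x$.

Define a vector $v_c$ over $\mathbb F_2$ as follows. Its entry $v_c[\sigma,\Lambda]$ is the parity of the number of signings of $G[X\cup V_x]$ that equal $\sigma$ on $X$ and use exactly the set $\Lambda$ of (colour, sign) pairs on $V_x$. The dimension is at most $2^{k+4}$.

For each node $x$ and integer $\rho$, we store at most $2^{k+4}$ colourings of $V_x$ with $\rho$ red vertices, keeping their costs, vectors and back-pointers. We maintain this invariant:

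> For every colouring $c$ of $V_x$ with $\rho$ red vertices, $v_c$ is a sum of vectors of stored colourings, each costing no more than $c$.

At a leaf, store all colourings. Now suppose $x$ has children with $n_1,n_2$ vertices, coloured by $c_1,c_2$ with $\rho_1,\rho_2$ red vertices. Then
$$v_{c_1\cup c_2}[\sigma,\Lambda]=\sum_{\Lambda_1\cup\Lambda_2=\Lambda}v_{c_1}[\sigma,\Lambda_1]\,v_{c_2}[\sigma,\Lambda_2].$$
At a join node, omit the terms in which some colour occurs with one sign in $\Lambda_1$ and the opposite sign in $\Lambda_2$. Costs add, with the extra term $\rho_1(n_2-\rho_2)+\rho_2(n_1-\rho_1)$ at a join.

The vector formula is bilinear, and the extra cost depends only on $\rho_1,\rho_2$. Hence the combinations of stored colourings have the spanning property in the invariant.

Insert these combinations one at a time. After each insertion, scan the colourings stored for that $\rho$ by increasing cost, and discard any whose vector is spanned by earlier ones. This preserves the property and enforces the size bound.

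A node takes time $2^{O(k)}n_1n_2$, and these products sum to at most $n^2$ over the cotree.

At the root, an optimal colouring has a vector with odd coordinate sum. By the invariant, so does some stored colouring of no greater cost. Return the cheapest stored colouring with odd coordinate sum, including the cost inside $X$. ∎

The dependence on $k$ cannot be improved to $2^{o(k)}$ under ETH. Indeed, $k\le n$, and the reduction from 3,4-SAT to subcubic instances in [1] has linear size.

## 7. Proof of Theorem 4

We reduce from Multicoloured Clique with $k\ge2$ classes, each identified with $[n]$. This problem is W[1]-hard and has no $f(k)n^{o(k)}$ algorithm under ETH [15]. We may assume that every two classes are joined by an edge.

**Construction.** There are $\gamma=k+\binom k2$ *groups*. The *options* of group $i$ are the vertices of class $i$. The options of group $\{i,j\}$ are the edges between classes $i$ and $j$. Let $N$ be the total number of options.

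Each option $o$ has a *centre* $c_o$, some private *token* vertices, and a number $\kappa_o$:

- Option $a$ of group $i$ has $a$ tokens, placed in a set $A_i$. Put $\kappa_o=(k-1)a^2$.
- An edge from vertex $a$ of class $i$ to vertex $a'$ of class $j$ has $a$ tokens in a set $A_{ij}$ and $a'$ tokens in a set $A_{ji}$. Put $\kappa_o=a^2+a'^2$.

Join $A_i$ completely to $A_{ij}$ for all $j\ne i$. Let $q$ be the number of these *token edges*. Let $D_o$ be the total degree, in these edges, of the tokens of $o$. Put
$$P=2N+2q+1,\qquad\ell=\gamma P+2(N-\gamma).$$

Add vertices $s,t$ and a vertex $s_g$ for each group $g$. Let $T=\{t\}$, and let $S$ consist of $s$ and all the $s_g$.

A *link of weight $w$* is a set of $w$ internally disjoint paths of length two. For each option $o$ of group $g$, link $c_o$:

- to each of $s$ and $s_g$, with weight $1$;
- to each of its tokens, with weight $\ell+1$;
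- to $t$, with weight $P+\kappa_o-D_o>0$.

The graph is simple, connected and of polynomial size.

**Correctness.** Consider a feasible colouring of cost at most $\ell$. Every token has the colour of its centre. Every group $g$ has a red centre, since $s_g$ must reach $s$.

If more than $\gamma$ centres were red, their links to $t$ would cost at least $(\gamma+1)P-2q>\ell$. So each group has exactly one red centre.

Let $a_i$ and $a_{ij}$ count the red tokens in $A_i$ and $A_{ij}$. The token edges cost
$$\sum_{o\text{ red}}D_o-2\sum_{i\ne j}a_ia_{ij},$$
where the last sum is over ordered pairs. Adding the links, the total cost is at least
$$2(N-\gamma)+\gamma P+\sum_{i\ne j}(a_i-a_{ij})^2.\tag{3}$$
Thus $a_i=a_{ij}$ for all $i\ne j$, and the chosen vertices form a clique.

Conversely, given a clique, colour $S$ and the corresponding centres red, and colour $t$ and the other centres blue. Give every token and every internal link vertex the colour of its centre. This colouring is feasible and has cost exactly (3), which equals $\ell$.

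**Clique-width.** Reserve one label for each $A_i$, one for $s$, one for $t$, and one for finished vertices. Build the vertex groups first, and then the edge groups one at a time.

Six reusable labels suffice for this. They hold the current $s_g$, the current centre, the current token, the internal vertices of the current link, and the sets $A_{ij}$ and $A_{ji}$. After building group $\{i,j\}$, join $A_{ij}$ to $A_i$ and $A_{ji}$ to $A_j$, and relabel the group's vertices as finished. This gives a $(k+9)$-expression in polynomial time, and both claims follow. ∎
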